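\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rema}{Remark}
\newtheorem{defin}{Definition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Smooth linearization of non-commuting diffeomorphisms in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a dense subgroup of a perfect Lie group $G$ act on a homogeneous space of $G$. We prove that every topological conjugacy between this action and a smooth one is smooth. The result is global, holds in every dimension and requires no arithmetic condition. In particular, a minimal equicontinuous group of diffeomorphisms of a closed simply connected manifold preserves a smooth Riemannian metric.
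\end{abstract}

\section{Introduction}

In this paper we prove a global linearization theorem for groups of diffeomorphisms in arbitrary dimension (Theorems \ref{main} and \ref{conj} below). Here is a special case. Suppose that a homeomorphism $h$ conjugates two rotations of the sphere $S^2$, generating a dense subgroup of $SO(3)$, to two smooth diffeomorphisms. Then $h$ is smooth. The diffeomorphisms need not be close to rotations or preserve a volume, and nothing else is asked of the rotations.

The model for such a statement comes from the circle. Herman \cite{H} and Yoccoz \cite{Y} proved that a smooth circle diffeomorphism with Diophantine rotation number is smoothly conjugate to a rotation. Motivated by foliations of codimension one, Moser \cite{M} asked whether this extends to commuting diffeomorphisms whose rotation numbers are only simultaneously Diophantine, and he proved it near rotations. Fayad and Khanin \cite{FK} gave the global answer (see \cite{P} for a recent approach by renormalization).

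Their theorem can be read as follows. By Denjoy's theorem, the commuting diffeomorphisms embed in a continuous action of the group $\T=\R/\Z$. A dense subgroup of $\T$ then acts smoothly, and the arithmetic condition forces all of $\T$ to do so. In this form Moser's problem makes sense for any Lie group and any manifold: {\it if a connected Lie group $G$ acts continuously, and a dense subgroup acts by diffeomorphisms, is the action of $G$ smooth?} When every element of $G$ is assumed to act by a diffeomorphism, the answer is the classical theorem of Bochner and Montgomery \cite{BM}. For a dense subgroup, Arnol'd's examples \cite{A} show that small divisors can be an obstruction.

We show that the answer is always positive when $G$ is perfect, for instance semisimple. Among simply connected groups, this condition is also necessary.

The global theory on the circle rests on distortion estimates that have no counterpart in higher dimension; see \cite{K} for the rigidity questions that arise there. The earlier results closest to ours are of three kinds. Dolgopyat and Krikorian \cite{DK}, and then DeWitt \cite{D}, linearized {\it small perturbations} of generators of a dense group of isometries of a sphere, or of an isotropic manifold, when the random Lyapunov exponents vanish. For groups with property (T), Fisher and Margulis \cite{FM} proved local rigidity of isometric actions. For groups with strong property (T), Brown, Fisher and Hurtado \cite{BFH} deduced an invariant metric from subexponential growth of derivatives. These arguments do not apply to free groups. Finally, on the circle, Eskif and Rebelo \cite{ER} proved rigidity of conjugacies between analytic groups that are both assumed to be locally non-discrete in the $C^2$ topology. To our knowledge, our result is new already for the pair of diffeomorphisms of $S^2$ considered above.

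Our method says nothing about solvable groups. In particular it does not address translations of tori.

\section{Results}

Manifolds are smooth, second countable and without boundary. Let $r\in(1,\infty]\cup\{\omega\}$. Non-integer values refer to H\"older classes, and for $r=\omega$ the manifolds are real analytic. For finite $r$, a map is of class $C^{r-}$ if it is $C^s$ for all $s<r$. For $r=\infty$ or $\omega$, $C^{r-}$ means $C^r$, and ``$s<r$'' means that $s$ is any real number.

A connected Lie group $G$ with Lie algebra $\g$ is {\it perfect} if $[\g,\g]=\g$. In general we denote by $G_\infty$ the connected subgroup whose Lie algebra is the last term of the derived series of $\g$. It is perfect, and it equals $G$ when $G$ is perfect.

\begin{theo}\label{main}
Let a connected Lie group $G$ act continuously on a manifold $M$. Assume that the elements of a dense subgroup $\Gamma\subset G$ act by $C^r$ diffeomorphisms. Then every element of $G_\infty$ acts by a $C^{r-}$ diffeomorphism.
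\end{theo}

The action need not be transitive and $M$ need not be compact. Recall the Bochner--Montgomery theorem \cite{BM}, \cite[\S5.2]{MZ}: a continuous action of a Lie group by $C^k$ diffeomorphisms, $k\in\{1,2,\dots,\infty,\omega\}$, is jointly of class $C^k$. So for $r=\infty$ or $\omega$ we obtain a $C^r$ action of $G_\infty$. In the transitive case this gives global rigidity.

\begin{theo}\label{conj}
Let $X$ be a homogeneous space of a connected Lie group $G$ on which $G_\infty$ acts transitively, and let $\Gamma\subset G$ be a dense subgroup. Let $h:X\to M$ be a homeomorphism such that $h\gamma h^{-1}$ is a $C^r$ diffeomorphism for every $\gamma\in\Gamma$. Then $h$ is a $C^{r-}$ diffeomorphism.
\end{theo}

This applies to all dense groups of rotations of $S^d$, $d\ge2$, and to all dense groups of projective or M\"obius transformations.

\begin{rema}
If $G$ is simply connected and not perfect, then $G_\infty$ cannot be replaced by $G$ in Theorem \ref{main}. Indeed, there is a surjective Lie group homomorphism $p:G\to\R$. Take an analytic circle diffeomorphism $hR_\theta h^{-1}$, with $R_\theta$ an irrational rotation and $h$ not absolutely continuous \cite{A}, and let $g$ act by $hR_{p(g)}h^{-1}$. The dense subgroup $p^{-1}(\Z+\theta\Z)$ acts analytically, but the action of $G$ is not $C^1$.
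\end{rema}

In finite regularity the loss of derivatives is arbitrarily small. It cannot be removed, and differentiable rigidity fails for $C^1$ actions.

\begin{prop}\label{sharp}
Let $\Gamma\subset SO(3)$ be finitely generated and dense, and let $r\ge1$ be an integer. There is a homeomorphism $h$ of $S^2$, not of class $C^r$, such that $h\Gamma h^{-1}$ consists of $C^r$ diffeomorphisms.
\end{prop}

No Lie group appears in the hypotheses of our first corollary. On the circle, its conclusion is what Fayad and Khanin obtain under their arithmetic condition.

\begin{cor}\label{equi}
Let $M$ be a closed connected manifold with finite fundamental group. Let $\Gamma$ be an equicontinuous group of $C^r$ diffeomorphisms of $M$ with a dense orbit. Then $\Gamma$ is $C^{r-}$-conjugate to a group of isometries of a compact homogeneous Riemannian manifold. In particular, for $r=\infty$, it preserves a smooth Riemannian metric.
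\end{cor}

The second corollary concerns the foliated version of Moser's problem, which corresponds to Lie foliations with group $\R$.

\begin{cor}\label{fol}
Let $G$ be simply connected and perfect, and let $\mathcal F$ be a Lie $G$-foliation with dense leaves on a closed connected manifold. Every homeomorphism that carries $\mathcal F$ to a $C^\infty$ foliation is transversely a $C^\infty$ diffeomorphism.
\end{cor}

\section{Plan of the proof of Theorem \ref{main}}

The proof is local near a point of $M$. Most of it deals with one simple quotient $\pi:G\to Q$, and produces elements of $G$ that are smooth near this point and whose images fill an open subset of $Q$.

We first consider words in $\Gamma$ whose partial products remain in a fixed neighborhood of the identity of $G$. They form an equicontinuous family, so their derivatives grow subexponentially. On the other hand, there are exponentially many such words. By the pigeonhole principle, many of them have almost the same $1$-jet. Their quotients are very close to the identity on a very small ball, and generate a group whose image in $Q$ is not solvable (Section \ref{paths}).

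Iterated commutators of these elements converge to the identity on a fixed ball. We have no a priori relation between their size in $Q$ and their size as diffeomorphisms, since we know no modulus of continuity for the action. We get around this by combining commutators of different depths. For every small $\delta$, we obtain an element whose size in $Q$ is $\delta$ up to a power of $\ln(1/\delta)$, and whose $C^s$ distance to the identity is smaller than any negative power of $\ln(1/\delta)$. Having elements at all scales plays the role that overlapping Diophantine strings play in \cite{FK}, except that here it comes for free. Every element of $Q$ near the identity is then represented by an infinite product that converges in $C^s$ (Section \ref{simple}).

An induction on the dimension leads from the simple quotients to $G$ (Section \ref{whole}). The other statements are proved in Section \ref{last}.

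Several ideas are borrowed. The convergence of iterated commutators of diffeomorphisms is due to Ghys \cite{G}, following Zassenhaus. Pigeonhole arguments that produce elements close to the identity on small domains appear in \cite{DKN} on the circle and in \cite{HKR} on the sphere. The growth of dense subgroups along bounded paths was studied by Carri\`ere \cite{C} and by Breuillard and Gelander \cite{BG1}. The approximation of group elements, scale after scale, by products of commutators is the principle of the Solovay--Kitaev algorithm \cite{DN}.

\section{Preliminary: maps close to the identity}\label{prelim}

We may replace $G$ by its universal cover and $\Gamma$ by its preimage. The derived subgroups of $G$ are then closed and simply connected, and those of $\Gamma$ are dense in them. We may therefore assume, until the end of Section \ref{whole}, that {\it $G$ is simply connected and perfect}.

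Fix a point of $M$ and a chart that identifies it with $0\in\R^d$ and a neighborhood of it with $\R^d$. Fix $\alpha\in(0,1)$ with $1+\alpha<r$. A {\it ball} is a closed ball centered at $0$. If $r=\omega$, then in Sections \ref{prelim}--\ref{simple} balls are taken in $\mathbb C^d$, and maps are replaced by their holomorphic extensions, viewed as smooth maps in $2d$ real variables.

Let $|g|$ be the distance from $g$ to the identity $e$ for a right-invariant Riemannian metric on $G$. We write $[f,g]=fgf^{-1}g^{-1}$. If $g\in\Gamma$ is defined in the chart near a ball $B$, we put
$$\|g\|_{s,B}=|g|+\|g-{\rm id}\|_{C^s(B)},$$
and we omit $B$ when it is clear.

We use the standard estimates for interpolation, composition and inversion in H\"older spaces \cite[Appendix A]{Ho}. The one for composition reads
$$\|\varphi\circ F\|_{C^s}\le C_s(\|\varphi\|_{C^s}+\|\varphi\|_{C^1}\|F\|_{C^s}),\qquad s\ge1,$$
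when $\|F\|_{C^1}$ is bounded. Fix a ball $B$ and an integer $p\geq 4$. The following hold on all balls between $\frac12B$ and $B$, with constants that depend only on $G,d,p$, the exponents and the radius of $B$. First,
\begin{equation}\label{interp}
\|g\|_s\le C\|g\|_0^{1-s/s'}\|g\|_{s'}^{s/s'},\qquad 0<s<s'.
\end{equation}
Next, there is $c>0$ such that if $\|f_i\|_1\le c$, then any word $w$ of length at most $p$ in the $f_i^{\pm1}$ is defined on the ball whose radius is smaller by $C\max\|f_i\|_0$. On that ball,
\begin{gather}
\|w\|_s\le C_s\max\|f_i\|_s\quad(s\ge1),\qquad \|wf_1w^{-1}\|_0\le C\|f_1\|_0,\label{tame}\\
\|[f_1,f_2]\|_0\le C\big(\|f_1\|_1\|f_2\|_0+\|f_1\|_0\|f_2\|_1\big).\label{comm}
\end{gather}
For (\ref{comm}), write $f_i={\rm id}+\varphi_i$ and note that $f_1f_2-f_2f_1=(\varphi_1\circ f_2-\varphi_1)-(\varphi_2\circ f_1-\varphi_2)$.

Finally, consider any number of factors with $\sum\|f_i\|_{1,B}\le c$. The products $P_k=f_k\cdots f_1$ are defined on $\frac12B$ and are bounded in $C^1$. The composition estimate applied to $P_k-P_{k-1}=\varphi_k\circ P_{k-1}$ gives, for $s\geq1$,
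\begin{equation}\label{prod}
\|P_k\|_{s,\frac12B}\le\exp\Big(C_s\sum\|f_i\|_{s,B}\Big)-1.
\end{equation}
It also shows that $P_k$ converges in $G$ and in $C^s(\frac12B)$ if the sum is finite. Without the terms $|g|$, this holds for arbitrary maps.

\begin{defin}
A sequence $(\Sigma_j)_{j\ge j_0}$ of subsets of $\Gamma$ is {\it negligible} on $B$ if there are $\lambda>1$ and constants $C,C_s$ such that, for all $g\in\Sigma_j$ and $s<r$,
$$\|g\|_{0,B}\le C\exp(-\lambda^j),\qquad\|g\|_{s,B}\le C_s^{\,j+1}.$$
We call it negligible if this holds on some ball, after dropping finitely many terms.
\end{defin}

By (\ref{interp}), all the norms $\|g\|_s$, $s<r$, then decay doubly exponentially in $j$. The inverses of a negligible sequence form a negligible sequence. If $(\Sigma_j)$ is negligible on $B$, $u\in\Gamma$, and $u^{-1}(0)$ is interior to $B$, then $(u\Sigma_ju^{-1})$ is negligible. Indeed, on a smaller ball, $\|ugu^{-1}\|_0\le C\|g\|_0$ and $\|ugu^{-1}\|_s\le C_s(1+\|g\|_s)$. The condition on $u$ holds for all $u$ close enough to $e$.

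\begin{Lemma}\label{cascade}
Given $p$ and the radius of $B$, there is $\eta>0$ with the following property. Let $\Sigma_0\subset\Gamma$ be finite, with $\|g\|_{1+\alpha,B}\le\eta$ for $g\in\Sigma_0$. Assume that each element of $\Sigma_{j+1}$ is of the form $w[f,g]w^{-1}$, where $f,g\in\Sigma_j$ and $w$ is a word of length at most $p$ in $\Sigma_j^{\pm1}$. Then $(\Sigma_j)$ is negligible on $\frac12B$, and $|g|\le\eta$ on every $\Sigma_j$.
\end{Lemma}

\begin{proof}
Let $\epsilon_j,\tau_j,h_j$ be the maxima over $\Sigma_j$ of the norms of order $0$, $1$, $1+\alpha$. They are taken on a ball whose radius decreases by $C\epsilon_j$ at step $j$. Put $\theta=\alpha/(1+\alpha)$. As long as $\tau_j$ is small, (\ref{interp})--(\ref{comm}) give
$$\epsilon_{j+1}\le C\epsilon_j\tau_j,\qquad h_{j+1}\le Ch_j,\qquad\tau_j\le C\epsilon_j^\theta h_j^{1-\theta}.$$
Let $\lambda=1+\theta/2$, and take $\eta$ so small that $C^{j+2}\eta^{\theta\lambda^j/2}\le1$ for all $j$. By induction,
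$$h_j\le C^j,\qquad\epsilon_j\le\eta^{\lambda^j},\qquad\tau_j\le C^{-1}\eta^{\theta\lambda^j/2}.$$
For $\eta$ small, the $\tau_j$ stay small and the total loss of radius is less than half. For any other $s<r$, the norms of order $s$ are finite on $\Sigma_0$ and grow at most geometrically, by (\ref{tame}).
\end{proof}

\begin{Lemma}\label{digits}
Let $(\Sigma_j)$ be negligible and let $j_0$ be large. Let $Y_j$ be the set of all $y_k$ obtained by
$$y_1=f_1,\qquad y_i=[y_{i-1},f_i],\qquad f_i\in\Sigma_{j_i},\qquad j_0\le j_1\le\dots\le j_k=j,$$
where no index is used more than twice. Then $(Y_j)$ is negligible.
\end{Lemma}

\begin{proof}
We have $i\le2(j_i+1)$. As long as $\|y_{i-1}\|_1\le c$, estimates (\ref{tame}) and (\ref{comm}) give
$$\|y_i\|_0\le C\|f_i\|_1,\qquad\|y_i\|_s\le C_s^{\,i}\max_{l\le i}\|f_l\|_s\le\tilde C_s^{\,j_i+1}.$$
Now $\|f_i\|_1$ is doubly exponentially small in $j_i$. So (\ref{interp}) gives $\|y_i\|_1\le c$ if $j_0$ is large, and the induction continues. The total loss of radius is at most $C\sum_{j\ge j_0}\sup_{\Sigma_j}\|f\|_1$, which is small.
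\end{proof}

\section{Bounded paths}\label{paths}

In this section and the next, $\pi:G\to Q$ is a surjective homomorphism onto a Lie group whose Lie algebra $\q$ is simple. Our goal here is the following.

\begin{prop}\label{start}
Let $\eta>0$. After a homothety of the chart, there is a finite set $\Sigma\subset\Gamma$ such that $\|g\|_{1+\alpha}\le\eta$ on the unit ball for all $g\in\Sigma$, and $\pi(\Sigma)$ generates a non-solvable group.
\end{prop}

Fix a relatively compact open neighborhood $U$ of $e$ such that $\overline U(0)$ lies in the chart. Given a finite symmetric set $S\subset\Gamma$ containing $e$, a {\it path} of length $n$ is a sequence $g_0,\dots,g_n$ in $\Gamma\cap U$ with $s_j:=g_{j+1}g_j^{-1}\in S$. We write
$$x_j=g_j(0),\qquad A_{j,k}=D(g_kg_j^{-1})(x_j).$$
The points $x_j$ stay in a compact set and $S$ is finite. So the maps $s_j$ and $s_j^{-1}$ are defined, and uniformly bounded in $C^{1+\alpha}$, on neighborhoods of uniform size of $x_j$ and $x_{j+1}$.

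\subsection{Derivatives grow slowly}

\begin{Lemma}\label{slow}
There is a sequence $b_n=e^{o(n)}$ such that $\|A_{j,k}\|\le b_n$ for every path of length $n$ and all $0\le j,k\le n$.
\end{Lemma}

\begin{proof}
Paths can be reversed, so it is enough to bound $a_n=\sup\|A_{0,n}\|$, taken over all paths of length $n$. This sequence is submultiplicative. Suppose that $\chi=\lim\frac1n\ln a_n$ is positive. Choose $\epsilon>0$ such that $\mu=\chi-\epsilon$ satisfies $(1+\alpha)\mu>\chi+\epsilon$. Then $e^{\chi n}\le a_n\le Ce^{(\chi+\epsilon)n}$ for all $n$.

For each $n$, take a path and a vector $v_0\ne0$ such that the vectors $v_j=A_{0,j}v_0$ satisfy $|v_n|\ge\frac12e^{\chi n}|v_0|$. Let $k\le n$ maximize $|v_k|e^{-\mu k}$. Normalize so that $|v_k|=\delta$, a small constant chosen below. Then
$$|v_j|\le\delta e^{-\mu(k-j)}\quad(j\le k),\qquad|v_0|\le2\delta e^{-\epsilon n}.$$
Put $y_j=g_jg_0^{-1}(x_0+v_0)-x_j$. We claim that $|y_l-v_l|\le\frac\delta2e^{-\mu(k-l)}$ for $l\le k$. Assume this for all $j<l$. Then $y_{j+1}=A_{j,j+1}y_j+O(|y_j|^{1+\alpha})$ for these $j$, and so
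$$|y_l-v_l|\le C\sum_{j<l}e^{(\chi+\epsilon)(l-j)}\big(2\delta e^{-\mu(k-j)}\big)^{1+\alpha}\le C'\delta^{1+\alpha}e^{-\mu(k-l)}.$$
The claim follows if $\delta$ is small, independently of $n$.

Thus $g_kg_0^{-1}$ sends two points at distance at most $2\delta e^{-\epsilon n}$ to two points at distance at least $\delta/2$. For large $n$, this contradicts the equicontinuity of the compact set $\overline U\,\overline U^{-1}\subset G$ near $\overline U(0)$.
\end{proof}

\subsection{There are many paths}

We use the uniform Tits alternative \cite[Theorem 1.1]{BG2}: {\it for every finitely generated linear group that is not virtually solvable, there is $m$ such that, for every finite symmetric generating set, some two words of length at most $m$ freely generate a free group.}

\begin{Lemma}\label{free}
For every $L$, there are $L$ elements of $\Gamma\cap U$ whose images in $Q$ freely generate a free group.
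\end{Lemma}

\begin{proof}
We first recall why $\Gamma$ contains a finitely generated dense subgroup. Choose a finitely generated $\Gamma_0\subset\Gamma$ for which the identity component $H$ of $\overline{\Gamma_0}$ has maximal dimension. Adding finitely many elements to $\Gamma_0$ does not change $H$. So $H$ is normal in $G$, and every finitely generated subgroup of $\Gamma$ has discrete image in $G/H$. By the Zassenhaus lemma \cite[Theorem 8.16]{R}, any finitely many elements of $\Gamma$ near $e$ have their images in a connected nilpotent subgroup of $G/H$. By density, $G/H$ is nilpotent. Since it is perfect, $H=G$.

The linear group $\Ad\pi(\Gamma_0)$ is dense in $\Ad Q$, so it is not virtually solvable. Let $m$ be its constant. For any symmetric neighborhood $W$ of $e$, the set $\Gamma_0\cap W$ generates $\Gamma_0$, because $G$ is connected and $\Gamma_0$ is dense. So does a finite symmetric subset of it. Hence there are $a,b\in\Gamma\cap W^m$ whose images freely generate a free group. The elements $a^iba^{-i}$, $0\le i<L$, lie in $U$ if $W$ is small.
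\end{proof}

\begin{Lemma}\label{many}
One can choose $S$, and for each $n$ a finite indexed family of paths of length $n$ with $g_0=e$, with the following property. For every solvable subgroup $Z$ of $\Lambda=\pi(\Gamma)$ and every $q\in\Lambda$, the proportion of these paths with $\pi(g_n)\in qZ$ is at most $e^{-n}$.
\end{Lemma}

\begin{proof}
By density and compactness, there is a finite set $S_0\subset\Gamma$ such that for each $g\in\overline U^2$ some $c(g)\in S_0$ satisfies $c(g)g\in U$. Take $L\ge(2e\,\#S_0)^2$, where $e$ is Euler's number, and let $\mathcal A$ be a set of $L$ elements given by Lemma \ref{free}. To each sequence $(a_1,\dots,a_n)\in\mathcal A^n$, associate the path
$$g_j=c(a_jg_{j-1})\,a_jg_{j-1}.$$
We let $S$ consist of the identity, $S_0\mathcal A$ and its inverses.

View $\Lambda$ as a discrete group, and let $\sigma$ be the representation of $\Gamma$ on $\ell^2(\Lambda/Z)$. Since $Z$ is amenable, the representation of $\Lambda$ on this space is weakly contained in the regular one. In the regular representation, a sum of $L$ free generators has norm at most $2\sqrt L$ \cite{AO}. Hence the operator $T=\sum_{c\in S_0}\sum_{a\in\mathcal A}\sigma(ca)$ has norm at most $2\,\#S_0\sqrt L\le L/e$. The number of sequences with $\pi(g_n)\in qZ$ is at most $\langle T^n\delta_Z,\delta_{qZ}\rangle\le L^ne^{-n}$.
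\end{proof}

\subsection{Proof of Proposition \ref{start}}

Let $\rho=\exp(-n/4D)$, where $D=\dim G+d+d^2$. To each path of Lemma \ref{many}, associate the triple $(g_n,x_n,A_{0,n})$. By Lemma \ref{slow}, these triples are covered by at most $Cb_n^{d^2}e^{n/2}<e^n$ sets of diameter $\rho^2$, for $n$ large. One of these sets receives a proportion greater than $e^{-n}$ of the paths. Fix one path $(g_j^*)$ among them, and let $\Sigma$ consist of the elements $(g_n^*)^{-1}g_n$, where $(g_j)$ runs over all of them. By Lemma \ref{many}, $\pi(\Sigma)$ generates a non-solvable group. Also $|g|\le C\rho^2$ on $\Sigma$.

Along a path, consider the affine charts $\psi_j(z)=x_j+\rho A_{0,j}z$. The maps $\psi_{j+1}^{-1}s_j\psi_j$ and their inverses fix $0$ and have derivative the identity there. On the ball of radius $4$, their $C^{1+\alpha}$ distance to the identity is therefore at most $Cb_n^3\rho^\alpha$. For two paths with triples in the chosen set, the affine map $(\psi_n^*)^{-1}\psi_n$ is within $Cb_n\rho$ of the identity on that ball.

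Now $\psi_0=\psi_0^*$ is the homothety of ratio $\rho$, and $\psi_0^{-1}(g_n^*)^{-1}g_n\psi_0$ is a composition of $2n+1$ of the above maps. Since $nb_n^3\rho^\alpha\to0$, estimate (\ref{prod}) concludes the proof. \qed

\section{Proof of regularity over a simple quotient}\label{simple}

\begin{prop}\label{fill}
There are a ball $B$ and a compact set $\K\subset G$ such that $\pi(\K)$ is a neighborhood of the identity in $Q$ and the following holds. The elements of $\K$ are of class $C^{r-}$ on $B$, are uniformly bounded in $C^s(B)$ for each $s<r$, and have derivative within $1/2$ of the identity on $B$.
\end{prop}

Fix a Euclidean norm on $\q$. For $g$ near $e$, put
$$X(g)=\log\pi(g)\in\q,\qquad\ell(g)=-\ln|X(g)|.$$
For $f,g$ near $e$, with $X=X(f)$ and $Y=X(g)$, we have
\begin{equation}\label{bch}
X([f,g])=[X,Y]+O\big(|X||Y|(|X|+|Y|)\big).
\end{equation}

\begin{Lemma}\label{span}
For every neighborhood $W$ of $e$, there are a finite set $\U\subset\Gamma\cap W$ and $\kappa>0$ such that, for each $X\in\q$, the convex hull of the vectors $\pm\Ad(\pi u)X$, $u\in\U$, contains all vectors of norm at most $\kappa|X|$.
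\end{Lemma}

\begin{proof}
Let $X\in\q$ and $\xi\in\q^*$ be unit vectors. The analytic function $g\mapsto\xi(\Ad(\pi g)X)$ is not identically zero, since $\q$ is simple. So it is nonzero at some point of $\Gamma\cap W$. By compactness, there is a finite set $\U$ with $\max_{u\in\U}|\xi(\Ad(\pi u)X)|\ge\kappa$ for all such pairs $(X,\xi)$.
\end{proof}

We apply this lemma three times, each time to a given negligible sequence. We always take $W$ so small that the $\U$-conjugates of that sequence form a negligible sequence.

\subsection{A nontrivial negligible sequence}

\begin{Lemma}\label{nontriv}
There is a negligible sequence of elements $f_j\in\Gamma$ with $\pi(f_j)\ne e$.
\end{Lemma}

\begin{proof}
Let $p=\dim\q$. Let $\eta$ be given by Lemma \ref{cascade} for the unit ball, and small enough for the power series below to converge. Let $\Sigma_0$ be given by Proposition \ref{start}. From now on we keep the rescaled chart. Let $\Sigma_{j+1}$ consist of {\it all} the elements $w[f,g]w^{-1}$ allowed in Lemma \ref{cascade}. Then $(\Sigma_j)$ is negligible.

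Let $\h_j\subset\q$ be the Lie algebra generated by $X(\Sigma_j)$. We claim that $\h_{j+1}\supset[\h_j,\h_j]$. Let $V_k\subset\h_j$ be the span of the vectors $\Ad(\pi w)X([f,g])$, where $f,g\in\Sigma_j$ and $w$ is a word of length at most $k$ in $\Sigma_j^{\pm1}$. This increasing sequence of subspaces is constant from $k=p$ on. So $V=V_p$ is invariant under $\Ad(\pi f)$ for $f\in\Sigma_j$, and hence under its logarithm $\ad X(f)$. Thus $V$ is an ideal of $\h_j$, and it is contained in $\h_{j+1}$.

Let $X,Y\in X(\Sigma_j)$. Then $\exp X\exp Y\exp(-X)=\exp Y'\exp Y$ with $Y'\in V$. By the Campbell--Hausdorff formula, $(e^{\ad X}-1)Y\in V$. The operator $(e^{\ad X}-1)/\ad X$ is invertible and preserves $V$, so $[X,Y]\in V$. Hence $\h_j/V$ is abelian, which proves the claim.

The algebra $\h_0$ is not solvable, because $\pi(\Sigma_0)$ lies in the corresponding connected subgroup. So no $\h_j$ is zero, and we can choose $f_j\in\Sigma_j$ with $\pi(f_j)\ne e$.
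\end{proof}

\subsection{Control of the size in $Q$}

\begin{Lemma}\label{dyadic}
There are $a>0$ and a negligible sequence of elements $\beta_j\in\Gamma$ such that $2^ja\le\ell(\beta_j)\le\frac32\,2^ja$.
\end{Lemma}

\begin{proof}
Apply Lemma \ref{span} to the sequence $(f_j)$. Fix a large $i$, put $\delta=|X(f_i)|>0$, and define
$$\Sigma_0'=\{uf_iu^{-1}:u\in\U\},\qquad\Sigma'_{j+1}=\{[f,g]:f,g\in\Sigma_j'\}.$$
By Lemma \ref{cascade}, $(\Sigma_j')$ is negligible if $i$ is large. Let $r_j$ and $R_j$ be the inner and outer radii of the convex hull of $\pm X(\Sigma_j')$. Then $\kappa\delta\le r_0\le R_0\le C\delta$, and
$$R_{j+1}\le CR_j^2,\qquad r_{j+1}\ge cr_j^2-CR_j^3.$$
The first inequality follows from (\ref{bch}). For the second, let $\xi\in\q^*$ be a unit functional. Since $[\q,\q]=\q$, the bilinear form $\xi([X,Y])$ has norm at least some $c>0$ independent of $\xi$. Its maximum over pairs of points of the convex hull is thus at least $cr_j^2$. This maximum is attained at a pair of vertices, and (\ref{bch}) applies to them.

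For $\delta$ small, an induction now gives $(c'\delta)^{2^j}\le r_j\le R_j\le(C'\delta)^{2^j}$, with $c',C'$ independent of $\delta$. Indeed, these bounds imply $CR_j^3\le\frac c2r_j^2$ at each step. Take $\beta_j\in\Sigma_j'$ with $|X(\beta_j)|=R_j$, and $a=-\ln(C'\delta)$. For $i$ large, we have $-\ln(c'\delta)\le\frac32a$.
\end{proof}

\subsection{Elements at all scales}

\begin{Lemma}\label{scales}
There are a negligible sequence $(Y_j)$ and $K>0$ with the following property. For every large real $t$, there are $j\ge\log_2t-K$ and $y_t\in Y_j$ such that $|\ell(y_t)-t|\le K\ln t$.
\end{Lemma}

\begin{proof}
Apply Lemma \ref{span} to $(\beta_j)$, and let $\Sigma_j$ consist of $\beta_j$ and its $\U$-conjugates. Let $X,Y\in\q$. As $\q$ has trivial center, Lemma \ref{span} provides $u\in\U$ with $|[X,\Ad(\pi u)Y]|\ge\kappa'|X||Y|$, where $\kappa'>0$ is fixed. By (\ref{bch}), there is therefore a constant $C$ such that, whenever $y$ is near $e$ and $\ell(y)$ and $j$ are large enough, some $f\in\Sigma_j$ satisfies
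\begin{equation}\label{add}
\big|\ell([y,f])-\ell(y)-\ell(\beta_j)\big|\le C.
\end{equation}

Fix $j_0$ large, and let $(Y_j)$ be given by Lemma \ref{digits}. The numbers $\ell_j=\ell(\beta_j)$ increase, and $\ell_{j+1}\le3\ell_j$. Starting from $t$, subtract repeatedly the largest possible $\ell_j$ with $j\ge j_0$. This gives
$$t=\ell_{j_1}+\dots+\ell_{j_k}+t',\qquad0\le t'<\ell_{j_0},\qquad j_0\le j_1\le\dots\le j_k,$$
with no index used more than twice. Moreover $j_k=\log_2t+O(1)$, so $k=O(\ln t)$.

Start from $\beta_{j_1}$, and take successive commutators with elements of $\Sigma_{j_2},\dots,\Sigma_{j_k}$ chosen as in (\ref{add}). The value of $\ell$ increases at each step, so (\ref{add}) remains applicable. The result $y_t$ lies in $Y_{j_k}$, and $|\ell(y_t)-t|\le\ell_{j_0}+Ck$.
\end{proof}

\subsection{Proof of Proposition \ref{fill}}

Apply Lemma \ref{span} to $(Y_j)$. Let $2B$ be a ball on which the $\U$-conjugates of $(Y_j)$ and their inverses are negligible. For each large integer $n$, let $w_n=y_t$ with $t=n+2K\ln n$. Then
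\begin{equation}\label{size}
n^{-4K}e^{-n}\le|X(w_n)|\le n^{-K/2}e^{-n}.
\end{equation}
Since $w_n\in Y_j$ with $j\ge\log_2n-K$, for each $s<r$ there is $\nu_s>0$ such that
\begin{equation}\label{small}
\|uw_n^{\pm1}u^{-1}\|_{s,2B}\le C_s\exp(-n^{\nu_s}),\qquad u\in\U.
\end{equation}

Fix $n_0$ large, and let $q\in Q$ satisfy $|\log q|\le e^{-n_0}$. Starting from $q_{n_0}=q$, we construct elements $q_n$ with $|\log q_n|\le e^{-n}$. Given $q_n$, Lemma \ref{span} allows us to write
$$\log q_n=\sum_{u\in\U}c_u\Ad(\pi u)X(w_n),\qquad|c_u|\le\frac{e^{-n}}{\kappa|X(w_n)|}.$$
Let $k_u$ be the integer part of $c_u$, and put
$$z_n=\prod_{u\in\U}(uw_nu^{-1})^{k_u},\qquad q_{n+1}=q_n\pi(z_n)^{-1}.$$
By (\ref{size}) and the Campbell--Hausdorff formula,
$$|X(z_n)-\log q_n|\le C|X(w_n)|+Ce^{-2n}=o(e^{-n}).$$
Hence $|\log q_{n+1}|\le e^{-n-1}$. It follows that $\pi(z_n\cdots z_{n_0})\to q$.

By (\ref{size}), $z_n$ is a product of at most $Cn^{4K}$ factors, each satisfying (\ref{small}). The series $\sum n^{4K}\exp(-n^{\nu_s})$ converges for every $s<r$, and for $s=1$ its tail from $n_0$ on is as small as we wish. By (\ref{prod}), the products $z_n\cdots z_{n_0}$ converge to some $g\in G$, and they converge in $C^s(B)$ for every $s<r$, with bounds independent of $q$. If $r=\omega$, the limit is holomorphic inside $B$. By continuity of the action, the limit map is the action of $g$. We have $\pi(g)=q$.

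Let $\K$ be the closure in $G$ of the set of these elements $g$. It is compact. By the theorems of Ascoli and Montel, its elements have the required properties, on a slightly smaller ball. \qed

\section{From simple quotients to the whole group}\label{whole}

In this section, neighborhoods of $0$ are real even if $r=\omega$.

\begin{defin}
A compact set $\K\subset G$ is {\it regular} on an open neighborhood $O$ of $0$ if the following holds. Each $g\in\K$ maps $O$ into the chart by a $C^{r-}$ local diffeomorphism. On compact subsets of $O$, the norm of $(Dg)^{-1}$ and the $C^s$ norms of $g$, $s<r$, are bounded uniformly in $g\in\K$.

A quotient $\pi:G\to Q$ by a closed connected normal subgroup is {\it reached} if $\pi(\K)$ has nonempty interior for some regular set $\K$.
\end{defin}

We need two elementary facts.

(i) {\it Given $O'\Subset O$ and $p$, there is a neighborhood $W$ of $e$ such that, if $\K_1,\dots,\K_p\subset W$ are regular on $O$, then $\K_1^{\pm1}\cdots\K_p^{\pm1}$ is regular on $O'$.} Indeed, for $W$ small, all the partial products send $O'$ into a fixed compact subset of $O$. Note that finite subsets of $\Gamma$ close to $e$ are regular on any given bounded $O$.

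(ii) {\it If $Q$ is reached, there is $O$ such that every neighborhood $W$ of $e$ contains a set $\K$, regular on $O$, whose image is a neighborhood of $e$ in $Q$.} To see this, let $\K_0$ be regular on $O_0$, with $\pi(\K_0)$ of nonempty interior. Take $O\Subset O_0$, and shrink $W$ so that $W(O)\Subset O_0$. Write $\K_0$ as a finite union of compact sets $\K_i$ with $\K_i^{-1}\K_i\subset W$. One of the sets $\pi(\K_i)$ has an interior point $\pi(c)$, with $c\in\K_i$. Take $\K=c^{-1}\K_i$.

\begin{prop}\label{reach}
Every quotient $Q$ as above is reached. In particular, some neighborhood of $e$ in $G$ is regular.
\end{prop}

\begin{proof}
We argue by induction on $\dim Q$. Since $G$ is simply connected, every ideal of $\g$ defines such a quotient. The trivial group is reached, and so is $Q$ when its Lie algebra $\q$ is simple, by Proposition \ref{fill}. Otherwise $\q$, being perfect, has a minimal nonzero ideal $\mathfrak a\ne\q$. Let $A\subset Q$ be the corresponding closed connected subgroup. By induction, $Q/A$ is reached.

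The products formed below have a number of factors bounded in terms of $\dim G$. By (ii), all the factors can be chosen regular on one fixed $O$ and as close to $e$ as we like. So by (i), these products are regular. Let $\K$ be such a small regular set whose image in $Q/A$ is a neighborhood of $e$.

\smallskip
{\it Case 1: $\mathfrak a$ is central.} A linear form that vanishes on $(\Ad(\pi u)-1)\q$ for all $u\in\Gamma$ near $e$ vanishes on $[\q,\q]=\q$. So there are $u_1,\dots,u_p\in\Gamma$ near $e$, with $p\le\dim\q$, such that
$$(q_1,\dots,q_p)\longmapsto\prod_i[\pi(u_i),q_i]$$
is a submersion $Q^p\to Q$ at the identity. This map factors through $(Q/A)^p$. Hence the regular set $\prod_i[u_i,\K]$ projects onto a neighborhood of $e$ in $Q$.

\smallskip
{\it Case 2: $\mathfrak a$ is not central.} By minimality, $\mathfrak a$ is abelian or simple, and it meets the center of $\q$ trivially. Its centralizer $\mathfrak z$ is a nonzero ideal: it contains $\mathfrak a$ in the abelian case, and $\q=\mathfrak a\oplus\mathfrak z$ in the simple case. Let $Z$ be the corresponding connected subgroup. By induction, $Q/Z$ is reached. Let $\K'$ be a small regular set whose image in $Q/Z$ is a neighborhood of $e$.

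If $\pi(\K)$ has nonempty interior, we are done. Otherwise it is closed and nowhere dense, while $\pi(\K)A$ is a neighborhood of $e$. By density, there is $\gamma\in\Gamma$ close to $e$ with $\pi(\gamma)\in\pi(\K)A\setminus\pi(\K)$. Hence, for some $c\in\K$, the element $k=c^{-1}\gamma$ satisfies $\pi(k)\in A\setminus\{e\}$.

The map $q\mapsto[q,\pi(k)]$ takes values in $A$ and factors through $Q/Z$. Its derivative at $e$ is $1-\Ad\pi(k)$. This is nonzero, because $\pi(k)$ is the exponential of a small non-central vector. By minimality of $\mathfrak a$, and by density and analyticity as in Lemma \ref{span}, the image of this derivative has conjugates spanning $\mathfrak a$ under some $u_1,\dots,u_p\in\Gamma$ near $e$, with $p\le\dim\mathfrak a$. Therefore the set
$$\K''=\prod_iu_i[\K',k]u_i^{-1}$$
projects onto a neighborhood of $e$ in $A$.

Finally, use (ii) to choose a much smaller regular set $\K_1$ whose image in $Q/A$ is a neighborhood of $e$. Every $q\in Q$ close enough to $e$ can be written $\pi(c_1)a$, with $c_1\in\K_1$ and with $a\in A$ so close to $e$ that $a\in\pi(\K'')$. So the regular set $\K_1\K''$ projects onto a neighborhood of $e$ in $Q$.
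\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\K$ be a regular neighborhood of $e$. By density, every $g\in G$ can be written $\gamma k$ with $\gamma\in\Gamma$ and $k\in\K$. So $g$ is a $C^{r-}$ local diffeomorphism near the point fixed in Section \ref{prelim}. That point was arbitrary, and $g$ is a homeomorphism.
\end{proof}

\section{Regularity of the conjugacy}\label{last}

\subsection{Proof of Theorem \ref{conj}}
As in Section \ref{prelim}, we may assume that $G$ is simply connected and perfect. Transport its action to $M$ by $h$. By Theorem \ref{main} and the Bochner--Montgomery theorem, this action is jointly $C^1$, and jointly $C^r$ if $r=\infty$ or $\omega$. Since $h(gx)=gh(x)$, the map $h$ has the same regularity. It has constant rank by equivariance, and it is a homeomorphism, so it is a diffeomorphism.

It remains to treat finite $r$. Fix $x\in X$ and a chart at $h(x)$. Let $\psi$ be a smooth probability density for a right Haar measure, supported in a small regular neighborhood of $e$ (Proposition \ref{reach}). For $y$ near $h(x)$, put
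$$\Phi(y)=\int_G g(y)\,\psi(g)\,dg.$$
Then $\Phi$ is $C^{r-}$. Its derivative at $h(x)$ is close to the identity, so it is a local diffeomorphism. On the other hand,
$$\Phi(h(ax))=\int_G g(h(x))\,\psi(ga^{-1})\,dg$$
is a smooth function of $a$ near $e$. So $\Phi\circ h$ is smooth near $x$, and $h$ is $C^{r-}$. \qed

\subsection{Proof of Corollary \ref{equi}}
By Ascoli's theorem, the closure $K$ of $\Gamma$ in ${\rm Homeo}(M)$ is a compact group. It is transitive, since it has a closed dense orbit. A compact group acting faithfully and transitively on a connected manifold is a Lie group \cite[\S6.3]{MZ}. So there is a $K$-equivariant homeomorphism $h:X\to M$, where $X$ is a homogeneous space of $K$. This space carries an invariant analytic metric.

The identity component $G$ of $K$ is transitive, so $X=G/H$ for some closed subgroup $H$. The subgroup $\Gamma\cap G$ is dense in $G$, and $G_\infty=[G,G]$. The space $X$ fibers over the torus $G/G_\infty H$, with a compact manifold as fiber. Since $\pi_1(X)$ is finite, this torus is a point. So $G_\infty$ is transitive, and Theorem \ref{conj} applies to $h$. \qed

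\subsection{Proof of Corollary \ref{fol}}
By Fedida's theorem \cite[Chapter 4]{Mo}, the leaves of $\mathcal F$, lifted to the universal cover, are the fibers of a fibration onto $G$. Deck transformations act on $G$ by left translations, through a subgroup $\Gamma$. This subgroup is dense, because the leaves are dense.

Let $\mathcal F'$ be the image foliation. The given homeomorphism induces a homeomorphism $h$ from $G$ onto the leaf space $M$ of the lift of $\mathcal F'$. Local transversals to $\mathcal F'$ are charts of $M$, and the changes of charts are holonomy maps. So $M$ is a smooth manifold on which $\Gamma$ acts smoothly. Theorem \ref{conj} shows that $h$ is a smooth diffeomorphism. \qed

\subsection{Proof of Proposition \ref{sharp}}
Fix a finite symmetric generating set $S$ of $\Gamma$, and let $l(\gamma)$ be the word length. Take $x_0\in S^2$ with trivial stabilizer. Let $\xi$ be a smooth vector field supported in the open unit disc, with $\xi(y)=y$ near $0$. In normal coordinates at $x_0$, let $\varphi^t_\rho$ be the flow of $\rho^r\xi(y/\rho)$. It is supported in the disc $D_\rho$ of radius $\rho$. Uniformly for small $\rho$ and $|t|\le1$, we have $\|\varphi_\rho^t-{\rm id}\|_{C^r}\le C|t|$. For fixed $t$, $\varphi_\rho^t\to{\rm id}$ in $C^{r-1}$ as $\rho\to0$, while $\liminf_{\rho\to0}\|D^r\varphi_\rho^t\|_{C^0}$ tends to infinity with $t$.

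Given $L\le N$, put $t(\gamma)=L\max(0,1-l(\gamma)/N)$. Take $\rho$ so small that the discs $\gamma D_\rho$, $l(\gamma)\le N+1$, are disjoint. Let $\phi$ be equal to $\gamma\varphi_\rho^{t(\gamma)}\gamma^{-1}$ on each of them, and to the identity elsewhere. For $s\in S$, the map $s^{-1}\phi s\phi^{-1}$ equals $\gamma\varphi_\rho^{t(s\gamma)-t(\gamma)}\gamma^{-1}$ on $\gamma D_\rho$. Since the $\gamma$ are rotations, this map is within $CL/N$ of the identity in $C^r$.

Let $h_n$ be a smooth diffeomorphism. Choosing $L$, then $N$, then $\rho$, we obtain $h_{n+1}=h_n\phi$ with three properties: its $C^r$ norm exceeds $n+1$; the maps $h_{n+1}^{\pm1}$ are as $C^0$-close as we wish to $h_n^{\pm1}$; and $h_{n+1}sh_{n+1}^{-1}$ is within $2^{-n}$ of $h_nsh_n^{-1}$ in $C^r$ for all $s\in S$.

The $C^r$ norm is lower semicontinuous under uniform convergence. So, if the successive $C^0$ perturbations are small enough, $h_n$ converges to a homeomorphism $h$ whose $C^r$ norm is at least $n$ for every $n$. The maps $hsh^{-1}$, $s\in S$, are of class $C^r$, and $S$ is symmetric. \qed

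\end{document}
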